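\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hbf}{\mathbf H}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Xc}{\mathcal X}
\newcommand{\dee}{\,\mathrm d}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\brak}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{system}{System}
\theoremstyle{definition}
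\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Almost-sure exponential scalar mixing by the 3D stochastic Navier--Stokes equations without hyperviscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that passive scalars are almost surely mixed exponentially fast by global weak solutions of the 3D stochastic Navier--Stokes equations on the torus, for every viscosity and every initial velocity of finite energy. The result holds for all solutions obtained in the limit of vanishing hyperviscosity. The noise acts on every Fourier mode and may be real analytic in space. If its coefficients obey a power-law lower bound, then in both two and three dimensions the mixing rate is at least an explicit power of the viscosity. A single random constant serves for all scalar diffusivities $\kappa\in[0,1]$. This strengthens a theorem of Bedrossian, Blumenthal and Punshon-Smith, which requires hyperviscosity in 3D and does not quantify the dependence on the viscosity. The proof is an $L^2$ contraction estimate for the two-point motion. It uses no Lyapunov exponent, no Harris theorem and no ergodicity of the velocity.
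\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

A dye carried by a stirred fluid is drawn into ever finer filaments. The speed of this process is a basic question in the physics of turbulence \cite{SS} and in the analysis of transport equations; see e.g.\ \cite{Bressan,CDL,Seis13,IKX}. We consider a passive scalar $g_t$ on $\T^d$, $d=2,3$, with diffusivity $\kappa\ge0$,
\begin{equation}\label{eq:scalar}
\partial_tg_t+u_t\cdot\nabla g_t=\kappa\Delta g_t,\qquad g_0=g,\qquad\int g\dee x=0,
\end{equation}
where the velocity solves the randomly forced Navier--Stokes equations
\begin{equation}\label{eq:NS}
\partial_tu_t+u_t\cdot\nabla u_t+\nabla p_t=\nu\Delta u_t-\epsilon\Delta^2u_t+Q\dot W_t,\qquad\Div u_t=0 .
\end{equation}
Here $\nu>0$ is the viscosity and $\epsilon\ge0$ is an artificial hyperviscosity. For $\kappa=0$, Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} proved \emph{almost-sure exponential mixing},
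\begin{equation}\label{eq:mixintro}
\norm{g_t}_{H^{-s}}\le De^{-\hat\gamma t}\norm{g}_{H^s},
\end{equation}
with $\hat\gamma>0$ deterministic and $D$ random. They treated $d=2$, and $d=3$ with $\epsilon>0$. Their proof needs exponential moments of $\int_0^t\norm{\nabla u_s}_{L^\infty}\dee s$. For $d=3$ and $\epsilon=0$ no such bound is available, and one has to work with weak solutions. Their proof also relies on compactness and on Furstenberg's criterion, so it does not say how $\hat\gamma$ depends on $\nu$ or $\epsilon$.

In this paper we prove \eqref{eq:mixintro} with bounds independent of $\epsilon$, and deduce it for the 3D Navier--Stokes equations themselves. The proof is quantitative, and gives a rate polynomial in $\nu$ in both dimensions. It works because regularity of the velocity is needed only during short time windows that recur often. At all other times we use only the Markov property and incompressibility.

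\subsection{Fluid models}

Let $\T^d=(\R/2\pi\Z)^d$, with Lebesgue measure normalized to have mass one. For mean-zero scalars put $\norm{g}_{H^s}=\norm{(-\Delta)^{s/2}g}_{L^2}$. Let $\Hbf^s$ be the space of mean-zero, divergence-free $H^s$ vector fields, with norm $\norm{u}_s=\norm{(-\Delta)^{s/2}u}_{L^2}$, and put $\Hbf=\Hbf^4\subset C^2$.

Let $\{e_m\}$ be a real orthonormal Fourier basis of $\Hbf^0$, and write $|m|$ for the length of the wave vector of $e_m$. The forcing is $QW_t=\sum_mq_me_mW^m_t$, where the $W^m$ are independent standard Brownian motions. We always impose the following.

\begin{assumption}\label{a:noise}
We have $\Ec:=1+\sum_m|m|^8q_m^2<\infty$. Moreover, there are $c_Q>0$ and $\beta\in(0,2)$ such that $|q_m|\ge c_Q\exp(-|m|^\beta)$ for all $m$.
\end{assumption}

The next condition is used only for the polynomial bound on the rate.

\begin{assumption}\label{a:poly}
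There are $c_Q,\alpha>0$ such that $|q_m|\ge c_Q|m|^{-\alpha}$ for all $m$.
\end{assumption}

The hypothesis of \cite{BBPS}, namely $|q_m|\approx|m|^{-\alpha}$ with $\alpha>5d/2$, implies both. We take $\nu\in(0,1]$ and $\epsilon\in[0,1]$. This loses no generality, since the rescaling $u_t\mapsto\lambda u_{\lambda t}$ multiplies $\nu,\epsilon$ by $\lambda$ and $Q$ by $\lambda^{3/2}$.

\begin{system}[2D Navier--Stokes]\label{sys:2D}
Equation \eqref{eq:NS} with $d=2$ and $\epsilon=0$.
\end{system}
\begin{system}[3D hyperviscous Navier--Stokes]\label{sys:hyp}
Equation \eqref{eq:NS} with $d=3$ and $\epsilon>0$.
\end{system}
\begin{system}[3D Navier--Stokes]\label{sys:3D}
Equation \eqref{eq:NS} with $d=3$ and $\epsilon=0$.
\end{system}

Systems \ref{sys:2D} and \ref{sys:hyp} are globally well posed. To include System \ref{sys:3D} we take limits in $\Xc=L^2_{\rm loc}([0,\infty);\Hbf^0)$.

\begin{definition}\label{def:adm}
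A random element $u$ of $\Xc$ is an \emph{admissible solution with initial energy at most $K$} if it is the limit in law of solutions $u^n$ of System \ref{sys:2D} or \ref{sys:hyp} with the following properties. They have the given $d,\nu,Q$ and hyperviscosities $\epsilon_n\to\epsilon$. Their initial data lie in $\Hbf$, are independent of $W$, and satisfy $\E\norm{u^n_0}_0^2\le K$.
\end{definition}

The following is standard (see Section \ref{sec:wp}).

\begin{proposition}\label{prop:exist}
Let $u_0\in\Hbf^0$ and $K=\norm{u_0}_0^2$. For Systems \ref{sys:2D} and \ref{sys:hyp}, the solution starting from $u_0$ is admissible with initial energy at most $K$. System \ref{sys:3D} has a global weak martingale solution starting from $u_0$, with paths in $L^\infty_{\rm loc}\Hbf^0\cap L^2_{\rm loc}\Hbf^1$, which is admissible with initial energy at most $K$.
\end{proposition}

Every admissible solution has paths in $L^2_{\rm loc}\Hbf^1$. Hence \eqref{eq:scalar} has a unique solution for each $g\in L^2$ and $\kappa\ge0$, by the theory of DiPerna and Lions (Lemma \ref{lem:DL}).

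\subsection{Main results and discussion}

\begin{theorem}\label{thm:main}
Suppose Assumption \ref{a:noise} holds. There is $\gamma=\gamma(d,\nu,Q)>0$, independent of $\epsilon$, with the following property. Let $u$ be an admissible solution of any of Systems \ref{sys:2D}--\ref{sys:3D} with initial energy at most $K$. Then there is a random constant $D\ge2$ such that:
\begin{itemize}
\item[(i)] Almost surely, for all $\kappa\in[0,1]$, $s\in[0,4]$, mean-zero $g\in H^s$ and $t\ge0$,
\begin{equation}\label{eq:main}
\norm{g_t}_{H^{-s}}\le\big(De^{-\gamma t}\big)^s\norm{g}_{H^s}.
\end{equation}
\item[(ii)] $\E D^8\le C\nu^{-1}\gamma^{-3}(1+K)$.
\item[(iii)] If Assumption \ref{a:poly} also holds, then $\gamma\ge c\,\nu^{48\alpha+141}$.
\end{itemize}
The constants $c,C>0$ depend only on $d$ and $Q$.
\end{theorem}

\begin{corollary}[Enhanced dissipation]\label{cor:diss}
In the setting of Theorem \ref{thm:main}, almost surely, for all $\kappa\in(0,1]$, mean-zero $g\in L^2$ and $t\ge0$,
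\[
\norm{g_t}_{L^2}^2\le\kappa^{-1}De^{-\gamma t}\norm{g}_{L^2}^2 .
\]
\end{corollary}

The proof also bounds the Lagrangian Lyapunov exponent from below, uniformly in $\epsilon$ and, under Assumption \ref{a:poly}, polynomially in $\nu$.

\begin{corollary}[Quantitative Lagrangian chaos]\label{cor:lyap}
Consider System \ref{sys:2D} or \ref{sys:hyp} with $u_0\in\Hbf$, and let $\phi^t$ be the flow of $u_t$. For every $x\in\T^d$, almost surely, $\liminf_{n\to\infty}\frac1n\log|D_x\phi^n|\ge\gamma$.
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} contains the main theorem of \cite{BBPS}. Given $s>0$ and $p\ge1$, apply \eqref{eq:main} with $s'=\min(s,4,8/p)$. This gives \eqref{eq:mixintro} with $\hat\gamma=\gamma s'$ and with a random constant whose $p$-th moment is $O(1+\norm{u_0}_0^2)$. The corresponding bound in \cite{BBPS} is exponential in the initial energy (the enstrophy when $d=2$) and involves a high Sobolev norm of $u_0$.
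\end{remark}

The theorem of \cite{BBPS} builds on the positive Lyapunov exponent found in \cite{BBPSchaos}, and it has been extended in several directions. Mixing uniformly in the diffusivity was proved in \cite{BBPSdiff}, with a separate random constant $D_\kappa$ for each $\kappa$. Cooperman and Rowan \cite{CR} proved mixing for System \ref{sys:2D} with as few as four forced modes. Lagrangian chaos for other degenerate noises in 2D is treated in \cite{NZZ,CZ}. Decay in expectation in a negative Sobolev space, with no loss of derivatives, was obtained in \cite{BFPS}. Agresti, Cooperman and Flynn \cite{ACF} showed that this last property survives perturbations, among them small diffusivity and mollification of the noise in time.

All of these works concern well-posed fluid models, with spatially Lipschitz velocities, at a fixed viscosity. For System \ref{sys:3D} there are ergodic theorems for the law of the \emph{velocity} \cite{DD,Odasso}. We know of no earlier theorem on scalar mixing for that system, and of no earlier polynomial lower bound in $\nu$ on the mixing rate for any of the three systems. For $\kappa=0$, exponential mixing is the fastest possible when $\int_0^t\norm{\nabla u_s}_{L^2}\dee s$ grows linearly \cite{CDL,Seis13,IKX}.

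\begin{remark}[Scope]
We force every mode, so Theorem \ref{thm:main} does not contain the result of \cite{CR}. For System \ref{sys:3D} we prove nothing about regularity or uniqueness, and nothing about weak solutions that are not admissible. The exponent in (iii) has not been optimized, and we do not expect it to be close to sharp.
\end{remark}

\section{Outline of the proof}\label{sec:outline}

We state here the main steps; they are proved in Sections \ref{sec:prelim}--\ref{sec:finish}. In Sections \ref{sec:twopoint}--\ref{sec:HPoutline}, $(u_t)$ solves System \ref{sys:2D} or \ref{sys:hyp} with deterministic data in $\Hbf$, and $\kappa\in[0,1]$ is fixed.

\subsection{Correlation decay via an $L^2$ estimate for the two-point motion}\label{sec:twopoint}

Let $\widetilde W$ be a standard Brownian motion in $\R^d$ independent of $W$, and define
\[
\phi^t(x)=x+\int_0^tu_s(\phi^s(x))\dee s+\sqrt{2\kappa}\,\widetilde W_t .
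\]
For each realization, $\phi^t$ is a volume-preserving diffeomorphism of $\T^d$. As in \cite{DKK,BBPS,BBPSdiff}, we study the Markov process $(u_t,x_t,y_t)=(u_t,\phi^t(x),\phi^t(y))$. We denote its semigroup and its transition kernels by $P_t$.

Let $\mathcal B_0$ be the space of bounded measurable $F:\Hbf\times\T^d\times\T^d\to\R$ such that $\int F(u,x,y)\dee y=0$ for every $(u,x)$. For such $F$ put
\[
\Nc F(u,x)=\int F(u,x,y)^2\dee y .
\]

\begin{theorem}\label{thm:2pt}
There is $\gamma_0=\gamma_0(d,\nu,Q)\in(0,1]$, independent of $\epsilon$ and $\kappa$, such that for all $F\in\mathcal B_0$, $(u,x)\in\Hbf\times\T^d$ and $t\ge0$,
\[
\norm{P_tF(u,x,\cdot)}_{L^2}\le2\,(1+\norm{u}_0^2)^{1/2}e^{-\gamma_0t}\,(\sup\Nc F)^{1/2}.
\]
Under Assumption \ref{a:poly}, $\gamma_0\gtrsim\nu^{48\alpha+141}$.
\end{theorem}

The pair $(u_t,x_t)$ does not depend on $y$, and $y\mapsto y_t$ preserves volume. Therefore $P_t\mathcal B_0\subset\mathcal B_0$, and
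\begin{equation}\label{eq:variance}
\Nc(P_tF)(u,x)+\int\Var_{(u,x,y)}\big[F(u_t,x_t,y_t)\big]\dee y=\E_{(u,x)}\,\Nc F(u_t,x_t).
\end{equation}
The variance term has a good sign however rough the velocity is. It is thus enough to show that, often enough, it accounts for a fixed fraction of the right-hand side.

\subsection{Regular times and overlap of transition kernels}

First, a velocity of moderate energy soon becomes regular with probability at least one half, uniformly in $\epsilon$.

\begin{proposition}\label{prop:regular}
There is $C_0=C_0(d,Q)\ge1$ such that the following holds with $L=C_0\nu^{-23}$. If $u\in\Hbf$ and $\norm{u}_0^2\le8\Ec/\nu$, then there is a deterministic time $t_*\in[0,\frac12]$ with $\P_u(\norm{u_{t_*}}_4\le L)\ge\frac12$.
\end{proposition}

Next, starting from a regular velocity, the noise can hide a displacement of $y$ that is a small fixed multiple of $\dist(x,y)$. Put $c_*=6^{-2d}/12$.

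\begin{proposition}\label{prop:overlap}
There are $0<\rho\le\tau\le\nu/2$, depending only on $d,\nu,Q$, with the following property. If $\norm{u}_4\le L$, $x\ne y$ and $\dist(y,y')\le\rho\dist(x,y)$, then the measure
\[
P_\tau((u,x,y),\cdot)\wedge P_\tau((u,x,y'),\cdot)
\]
has mass at least $c_*$. Under Assumption \ref{a:poly}, $\rho^2\gtrsim\nu^{48\alpha+141}$.
\end{proposition}

Both kernels start from the same velocity. We never have to couple two different velocities, or wait for the fluid to come nearly to rest. This is why the constants stay polynomial in $\nu$.

\subsection{A Hardy--Poincar\'e inequality}\label{sec:HPoutline}

Proposition \ref{prop:overlap} bounds the local oscillation of $y\mapsto P_\tau F(u,x,y)$ by the variance in \eqref{eq:variance}. The scale on which it does so shrinks to zero as $y\to x$. In $L^2$ this degeneracy is harmless.

\begin{proposition}\label{prop:HP}
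Let $x\in\T^d$ and $\rho\in(0,\frac12]$. Let $G,H$ be bounded measurable functions on $\T^d$ with $H\ge0$, and suppose that
\[
|G(y)-G(y')|\le H(y)+H(y')\quad\text{whenever }y\ne x\text{ and }\dist(y,y')\le\rho\dist(x,y).
\]
Then $\norm{G-\int G}_{L^2}\le C_d\,\rho^{-1}\norm{H}_{L^2}$.
\end{proposition}

\begin{remark}
Hardy's inequality plays the part that the positive Lyapunov exponent and the drift condition near the diagonal play in \cite{BBPS,CR}. The idea of deriving growth of random matrix products from a contraction on $L^2(\R^d)$ goes back to Furstenberg \cite{Fur} and Virtser \cite{Vir}. Energy methods for two-point equations, with weights that degenerate on the diagonal, have been used for the Kraichnan model \cite{CDG,Rowan} and, by Navarro-Fern\'andez and Seis \cite{NFS}, for a randomly shifted cellular flow. In those models the two-point equation is a PDE in finitely many variables. A smoothing estimate at the scale $\dist(x,y)$ is also central to \cite{CR}, where it is used in a Harris theorem.
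\end{remark}

\subsection{From mean-square decay to almost-sure decay}

Write $S^\kappa_{t_0,t}$ for the solution operator of the advection--diffusion equation from time $t_0$ to time $t$. Let $\{\varphi_k\}_{k\in\Z^d\setminus\{0\}}$ be the real orthonormal Fourier basis of mean-zero scalars, and put
\[
c_{kl}(t_0,t,\kappa)=\brak{\varphi_k,S^\kappa_{t_0,t}\varphi_l}.
\]
Theorem \ref{thm:2pt} gives exponential decay of $\E c_{kl}^2$, and this passes to the limit $\epsilon\to0$. The last step needs no equation for $u$ and no Lipschitz bound.

\begin{proposition}\label{prop:upgrade}
Let $u$ be a random element of $\Xc$, and let $M\ge1$ and $\gamma_0\in(0,1]$. Suppose that for all $k,l$, all $t_0,\kappa\in[0,1]$ and all $t\ge1$,
\[
\E\int_0^t\norm{u_s}_1^2\dee s\le Mt,\qquad\E\,c_{kl}(t_0,t,\kappa)^2\le Me^{-\gamma_0t}.
\]
Put $\gamma=\gamma_0/64$. Then there is a random constant $D\ge2$ with $\E D^8\lesssim M\gamma_0^{-3}$ such that, almost surely,
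\[
\norm{S^\kappa_{t_0,t}g}_{H^{-s}}\le(De^{-\gamma t})^s\norm{g}_{H^s}
\]
for all $t_0,\kappa\in[0,1]$, $t\ge t_0$, $s\in[0,4]$ and mean-zero $g\in H^s$.
\end{proposition}

\subsection{Notation}

The constants $c,C$, and those implicit in $\lesssim$, $\gtrsim$ and $\approx$, depend only on $d$ and $Q$ (including the constants in Assumptions \ref{a:noise} and \ref{a:poly}). They never depend on $\nu,\epsilon$ or $\kappa$. We write $\brak{\cdot,\cdot}_s$ for the inner product of $\Hbf^s$, and $\Pi_N$ for the projection onto the modes $|m|\le N$. The Hardy--Littlewood maximal function of a periodic function $f$ is $\Mc f$; recall that $\norm{\Mc f}_{L^2}\lesssim\norm{f}_{L^2}$. For probability measures $\mu,\mu'$, the largest measure below both is $\mu\wedge\mu'$. Its mass equals $\inf_S[\mu(S)+\mu'(S^c)]$.

\section{Preliminaries and regular times}\label{sec:prelim}

\subsection{Well-posedness and weak limits}\label{sec:wp}

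We write \eqref{eq:NS} as
\[
\mathrm du+\big(Au+B(u,u)\big)\dee t=Q\dee W,
\]
where $A=-\nu\Delta+\epsilon\Delta^2$ and $B(u,v)$ is the Leray projection of $u\cdot\nabla v$. Note that $\brak{Au,u}_s\ge\nu\norm{u}_{s+1}^2$. For $d\le3$ we have $\brak{B(u,u),u}_0=0$ and
\begin{equation}\label{eq:B}
|\brak{B(u,u),u}_1|\lesssim\norm{u}_1^{3/2}\norm{u}_2^{3/2},\qquad\norm{B(u,v)}_{s-1}\lesssim\norm{u}_s\norm{v}_s\quad(s=2,3,4).
\end{equation}
The first bound is H\"older's inequality with exponents $6,3,2$, followed by Sobolev embedding and interpolation. The second holds because $u\cdot\nabla v=\Div(u\otimes v)$ and $H^s$ is an algebra.

We use the following classical facts about Systems \ref{sys:2D} and \ref{sys:hyp}; see \cite{KS,DPZ} and \cite[Section 3.1]{BBPS}. For $u_0\in\Hbf^0$ there is a pathwise unique global solution. It is an adapted measurable function of $(u_0,W)$, it is a Markov process, and as an element of $\Xc$ it depends continuously on $u_0\in\Hbf^0$. If $u_0\in\Hbf$, its paths lie in $C([0,\infty);\Hbf)\cap L^2_{\rm loc}\Hbf^5$, and It\^o's formula applies to $\norm{u_t}_s^2$ for $s=0,\dots,4$. The case $s=0$ gives
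\begin{equation}\label{eq:energy}
\E\norm{u_t}_0^2\le e^{-2\nu t}\norm{u_0}_0^2+\Ec t,\qquad2\nu\,\E\int_0^t\norm{u_s}_1^2\dee s\le\norm{u_0}_0^2+\Ec t .
\end{equation}
By lower semicontinuity, an admissible solution with initial energy at most $K$ satisfies
\begin{equation}\label{eq:energylimit}
2\nu\,\E\int_0^t\norm{u_s}_1^2\dee s\le K+\Ec t .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
Take $u^n_0=\Pi_nu_0$. For Systems \ref{sys:2D} and \ref{sys:hyp}, take $\epsilon_n=\epsilon$ and use continuous dependence on the data.

For System \ref{sys:3D}, take $\epsilon_n=1/n$ and follow the compactness argument of Flandoli and G\k{a}tarek \cite{FG}. On each bounded time interval, the energy identity and the Burkholder--Davis--Gundy inequality bound $u^n$ in probability in $L^\infty\Hbf^0\cap L^2\Hbf^1$. Since $\norm{\partial_t(u^n-QW)}_{-4}\lesssim1+\norm{u^n}_0^2$, the sequence is also bounded in probability in $C^{1/3}\Hbf^{-4}$. By the Aubin--Lions and Arzel\`a--Ascoli theorems, it is tight in $\Xc\cap C([0,\infty);\Hbf^{-1})$.

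Pass to a subsequence along which $(u^n,QW)$ converges in law, and use Skorokhod's representation. Strong convergence in $\Xc$ handles the nonlinear term, and $\epsilon_n\Delta^2u^n\to0$ in distributions. Independence of the future increments of $W$ from the past of $(u,W)$ is preserved in the limit. The limit is therefore a weak martingale solution.
\end{proof}

\begin{lemma}\label{lem:DL}
Let $\Xc_1=L^2_{\rm loc}([0,\infty);\Hbf^1)$. For $u\in\Xc_1$, $\kappa\ge0$ and $g\in L^2$, the advection--diffusion equation has a unique distributional solution $g_t=S^\kappa_{t_0,t}g$ that is weakly continuous in $L^2$ and equals $g$ at time $t_0$. It satisfies
\begin{equation}\label{eq:scalarenergy}
\norm{g_t}_{L^2}^2+2\kappa\int_{t_0}^t\norm{\nabla g_s}_{L^2}^2\dee s\le\norm{g}_{L^2}^2 .
\end{equation}
For $f\in L^2$, the function $u\mapsto\brak{f,S^\kappa_{t_0,t}g}$ is continuous on $\Xc_1$ for the topology of $\Xc$.
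\end{lemma}

\begin{proof}
Mollify in space a solution with zero initial datum. The result solves the same equation with a source, and this source tends to zero in $L^1_{\rm loc}L^1$ by the commutator lemma \cite[Lemma II.1]{DL}. The $L^1$ norm of the mollified solution is at most the time integral of the $L^1$ norm of the source. This proves uniqueness.

Now let $u^n\to u$ in $\Xc$, and let $g^n$ be corresponding solutions satisfying \eqref{eq:scalarenergy}. For smooth $f$ the functions $t\mapsto\brak{f,g^n_t}$ are equicontinuous. So along a subsequence, $g^n_t$ converges weakly in $L^2$, locally uniformly in $t$. The products $u^ng^n$ converge in distributions, and the limit solves the equation with velocity $u$ and satisfies \eqref{eq:scalarenergy}. Taking $u^n$ smooth gives existence. For general $u^n\in\Xc_1$, uniqueness identifies the limit and gives continuity.
\end{proof}

\subsection{Regular times: proof of Proposition \ref{prop:regular}}

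We use the device of Foias, Guillop\'e and Temam \cite{FGT}; see \cite{DD} for its use with noise. Put $p_1=3$ and $p_2=p_3=p_4=2$. By \eqref{eq:B} and Young's inequality, for $s=1,\dots,4$,
\begin{equation}\label{eq:ito}
\mathrm d\norm{u_t}_s^2+\nu\norm{u_t}_{s+1}^2\dee t\le\big(C\nu^{3-2p_s}\norm{u_t}_s^{2p_s}+\Ec\big)\dee t+2\brak{u_t,Q\dee W_t}_s .
\end{equation}
Apply It\^o's formula to $\Phi(\norm{u_t}_s^2)$, where $\Phi(z)=-(1+z)^{1-p_s}/(p_s-1)$. On $[0,\infty)$ this function takes values in $[-1,0]$ and has derivative $(1+z)^{-p_s}$. It is concave, so the second-order term may be dropped. After localizing and taking expectations we obtain
\[
\nu\,\E\int_0^{1/2}\frac{\norm{u_t}_{s+1}^2}{(1+\norm{u_t}_s^2)^{p_s}}\dee t\lesssim\nu^{3-2p_s}.
\]
Combining this with \eqref{eq:energy} and $\norm{u}_0^2\le8\Ec/\nu$, we find that $\int_0^{1/2}\E Y_t\dee t\lesssim1$, where
\[
Y_t=\nu^2\norm{u_t}_1^2+\frac{\nu^4\norm{u_t}_2^2}{(1+\norm{u_t}_1^2)^3}+\frac{\nu^2\norm{u_t}_3^2}{(1+\norm{u_t}_2^2)^2}+\frac{\nu^2\norm{u_t}_4^2}{(1+\norm{u_t}_3^2)^2}.
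\]
Choose $t_*\in[0,\frac12]$ with $\E Y_{t_*}\le C$. With probability at least $\frac12$ we have $Y_{t_*}\le2C$. On this event, successively,
\[
\norm{u_{t_*}}_1^2\lesssim\nu^{-2},\qquad\norm{u_{t_*}}_2^2\lesssim\nu^{-10},\qquad\norm{u_{t_*}}_3^2\lesssim\nu^{-22},\qquad\norm{u_{t_*}}_4^2\lesssim\nu^{-46}.
\]
This proves the proposition. \qed

\section{Overlap of transition kernels}\label{sec:overlap}

To prove Proposition \ref{prop:overlap} we build a $2d$-parameter family of small shifts of the noise. Each shift leaves the velocity at time $\tau$ unchanged, while the two particles sweep out a set of the right size.

\subsection{Low modes acting on a pair of points}

Let $E$ be the span of the $e_m$ with $|m|\le3$. It is finite dimensional and invariant under translations, under $A$ and under $Q$. The next lemma refines the spanning condition in \cite[Section 6.1]{BBPS} by treating the position and the separation at different scales.

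\begin{lemma}\label{lem:span}
For $x\in\R^d$ and $z\in[-\pi,\pi]^d\setminus\{0\}$ there is a linear map $a=(a_1,a_2)\mapsto v_a$ from $\R^d\times\R^d$ to $E$ such that
\[
v_a(x)=a_1,\qquad\frac{v_a(x+z)-v_a(x)}{|z|}=a_2,\qquad\norm{v_a}_4\lesssim|a| .
\]
\end{lemma}

\begin{proof}
By translation we may take $x=0$. It suffices to construct $v_a$ for $a$ in the standard basis and extend linearly. Let $\mathbf e_1,\dots,\mathbf e_d$ be the coordinate vectors.

Choose $j$ with $|z_j|$ maximal and put $k=\mathbf e_j$, so that $|e^{ik\cdot z}-1|\gtrsim|z|$. Fix $l\ne j$. Since
\[
|e^{iz_j}-1|\le|e^{i(z_j+z_l)}-1|+|e^{iz_l}-1|,
\]
one of $k'=\mathbf e_l$ and $k'=\mathbf e_j+\mathbf e_l$ also satisfies $|e^{ik'\cdot z}-1|\gtrsim|z|$.

For real $\vartheta$ we have $|\sin\vartheta|+|\cos\vartheta-\cos2\vartheta|\gtrsim|e^{i\vartheta}-1|$, because the left side vanishes only on $2\pi\Z$, and there only to first order. For $p\perp k$, the fields
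\[
\xi\mapsto p\sin(k\cdot\xi),\qquad\xi\mapsto p\big(\cos(k\cdot\xi)-\cos(2k\cdot\xi)\big)
\]
lie in $E$ and vanish at $0$. A bounded multiple of one of them therefore equals $|z|p$ at $z$. The same holds for $k'$. The vectors $k,k'$ are not parallel and range over a finite set, so every $p\in\R^d$ is a sum of vectors of size $O(|p|)$ in $k^\perp$ and $(k')^\perp$. This settles the case $a=(0,p)$.

For $a=(p,0)$, start with $v(\xi)=\sum_ip_i\mathbf e_i\cos\xi_{i+1}$, with indices modulo $d$. Then $v\in E$, $v(0)=p$ and $|v(z)-v(0)|\lesssim|p||z|$. Correct $v$ by a field from the first case.
\end{proof}

\subsection{A control that returns the velocity to its trajectory}

Fix an initial velocity with $\norm{u_0}_4\le L$. Let $\theta\in(0,\frac12]$ be a small constant. It will be chosen in terms of $d$ and $Q$ in Section \ref{sec:overlapproof}, and until then no constant $C$ depends on it. Define
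\[
\tau=\theta\nu L^{-2},\qquad\sigma=\tau\wedge\inf\{t:\norm{u_t}_4\ge2L\},\qquad\chi(t)=\sin^2(2\pi t/\tau)\,\mathbf 1_{[0,\tau/2]}(t).
\]
Then $L\tau\le\theta$ and $\int_0^\tau\chi=\tau/4$. By \eqref{eq:ito} with $s=4$,
\[
4L^2\,\P(\sigma<\tau)\le\E\norm{u_\sigma}_4^2\le L^2+\tau(C\nu^{-1}L^4+\Ec)\le(1+C\theta)L^2 .
\]
Hence, for small $\theta$,
\begin{equation}\label{eq:stay}
\P(\sigma=\tau)\ge\tfrac12 .
\end{equation}

We want to add $\chi(t)v$ to the velocity, where $v\in E$. The nonlinear terms that this creates need not lie in the range of $Q$, so they cannot simply be cancelled. Instead we damp their effect by a feedback on low modes, as is usual in the ergodic theory of Navier--Stokes \cite{EMS,HM}. We let the frequency cutoff tend to infinity as $t\uparrow\tau$, so that the error vanishes exactly at time $\tau$. This last idea comes from null controllability and finite-time stabilization \cite{LR,Xiang}.

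\begin{lemma}\label{lem:control}
Let $\theta$ be small enough. For each $v\in E$ with $\norm{v}_4\le\frac12$ there are an adapted continuous process $r^v:[0,\sigma)\to\Hbf$ and a progressively measurable process $h^v:[0,\tau]\to\Hbf^0$ with the following properties.
\begin{itemize}
\item[(a)] We have $r^0=0$. For $t<\sigma$, $\norm{r^v_t}_4\le\frac12$ and $\norm{r^v_t-r^{v'}_t}_4\le C\sqrt\theta\norm{v-v'}_4$.
\item[(b)] $\int_0^\tau\norm{h^v_t}_0^2\dee t\le I\tau^{-1}\norm{v}_4^2$, where $I=I(d,\nu,Q,\theta)\in[1,\infty)$ is deterministic. Under Assumption \ref{a:poly}, $I\lesssim(\nu\tau)^{-\alpha}$.
\item[(c)] Let $u^v$ be the solution starting from $u_0$ and driven by $W+\int_0^\cdot h^v_s\dee s$. Almost surely, $u^v_t=u_t+\chi(t)v+r^v_t$ for $t<\sigma$, and $u^v_\tau=u_\tau$ on the event $\{\sigma=\tau\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $b=2/(2-\beta)>1$. For $t<\tau$ put
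\[
N(t)=\frac{(1-t/\tau)^{-b}}{\sqrt{\nu\tau}},\qquad\lambda(t)=\nu N(t)^2\ge\frac1\tau,\qquad\Lambda(t)=\int_0^t\lambda=\frac{(1-t/\tau)^{1-2b}-1}{2b-1}.
\]
Define $r=r^v$ pathwise by
\begin{equation}\label{eq:r}
\partial_tr+Ar+\lambda\Pi_Nr=B(u,u)-B(U,U),\qquad U=u+\chi v+r,\qquad r_0=0 .
\end{equation}
On compact subintervals of $[0,\sigma)$ the operator $\lambda\Pi_N$ is bounded and piecewise continuous in $t$. Also $\norm{e^{-tA}}_{\Hbf^3\to\Hbf^4}\lesssim(\nu t)^{-1/2}$. By \eqref{eq:B}, the usual contraction argument gives a unique local solution in $C\Hbf\cap L^2\Hbf^5$. It is adapted, and it continues in $[0,\sigma)$ as long as $\norm{r}_4$ stays bounded. Clearly $r^0=0$.

\emph{Proof of (a).} Consider an initial time interval on which $\norm{r^v}_4,\norm{r^{v'}}_4\le\frac12$. There the corresponding fields $U,U'$ have $\Hbf$ norm at most $3L$. With $\tilde r=r^v-r^{v'}$ and $\tilde v=v-v'$, \eqref{eq:B} gives
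\[
\norm{B(U,U)-B(U',U')}_3\lesssim L\big(\chi\norm{\tilde v}_4+\norm{\tilde r}_4\big).
\]
The $\Hbf^4$ energy estimate, Young's inequality and $\nu^{-1}L^2=\theta/\tau$ yield
\[
\frac{\mathrm d}{\mathrm dt}\norm{\tilde r}_4^2+\nu\norm{\tilde r}_5^2+2\lambda\norm{\Pi_N\tilde r}_4^2\le\frac{C\theta}\tau\big(\chi^2\norm{\tilde v}_4^2+\norm{\tilde r}_4^2\big).
\]
Since $\nu\norm{\tilde r}_5^2\ge\lambda\norm{(\mathrm{Id}-\Pi_N)\tilde r}_4^2$, the two damping terms together are at least $\lambda\norm{\tilde r}_4^2$. If $C\theta\le\frac12$, half of this absorbs the last term on the right. Now $\chi$ is supported in $[0,\tau/2]$ and $\Lambda(\tau/2)\lesssim1$, so Gr\"onwall's inequality gives
\begin{equation}\label{eq:rdecay}
\norm{\tilde r_t}_4^2\le C\theta e^{-\Lambda(t)/2}\norm{\tilde v}_4^2 .
\end{equation}
For $v'=0$ and $\theta$ small, this improves the assumed bound to $\norm{r^v}_4\le\frac14$. By continuity, $r^v$ exists and \eqref{eq:rdecay} holds on all of $[0,\sigma)$.

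\emph{Proof of (b).} Set
\[
h^v_t=\mathbf 1_{\{t<\sigma\}}\,Q^{-1}\big(\chi'(t)v+\chi(t)Av-\lambda(t)\Pi_{N(t)}r^v_t\big).
\]
The first two terms lie in $E$ and contribute at most $C\tau^{-1}\norm{v}_4^2$ to the integral. Let $\mathfrak q(N)=\min_{|m|\le N}|q_m|$. By \eqref{eq:rdecay} and the substitution $s=1-t/\tau$, the third term contributes at most
\[
C\tau^{-1}\norm{v}_4^2\int_0^1s^{-4b}\;\mathfrak q\big((\nu\tau)^{-1/2}s^{-b}\big)^{-2}\exp\Big(-\frac{s^{1-2b}}{4b-2}\Big)\dee s .
\]
Since $\beta b=2b-2$, Assumption \ref{a:noise} bounds the factor $\mathfrak q(\cdots)^{-2}$ by $C\exp\big(2(\nu\tau)^{-\beta/2}s^{2-2b}\big)$. As $s\to0$ we have $s^{2-2b}=o(s^{1-2b})$, so the integral is finite. Under Assumption \ref{a:poly} the same factor is at most $C(\nu\tau)^{-\alpha}s^{-2b\alpha}$, and the integral is $O((\nu\tau)^{-\alpha})$.

\emph{Proof of (c).} By (b) and Girsanov's theorem, the law of the shifted noise is absolutely continuous with respect to that of $W$. So $u^v$ is well defined and continuous in $\Hbf$. By \eqref{eq:r}, on $[0,\sigma)$ the field $U$ solves
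\[
\mathrm dU+\big(AU+B(U,U)\big)\dee t=Q(\mathrm dW+h^v\dee t).
\]
Pathwise uniqueness gives $u^v=U$ there. On $\{\sigma=\tau\}$, \eqref{eq:rdecay} shows that $U_t-u_t\to0$ as $t\uparrow\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:overlap}}\label{sec:overlapproof}

\emph{Step 1: coordinates and parameters.} Let $\ell=\dist(x,y)$. Lift the points to $\R^d$ so that
\[
y=x+\ell\eta_0,\qquad y'=x+\ell\eta_0',\qquad|\eta_0|=1,\qquad\ell\eta_0\in[-\pi,\pi]^d,\qquad|\eta_0'-\eta_0|\le\rho .
\]
We describe a pair of points by $\zeta=(\xi,\eta)\in\R^{2d}$, through the map $\iota(\zeta)=(\xi,\xi+\ell\eta)\in\T^d\times\T^d$. Put $\zeta_0=(x,\eta_0)$ and $\zeta_0'=(x,\eta_0')$. In these coordinates a velocity field $w$ moves the pair by the vector field
\[
\widehat w(\xi,\eta)=\Big(w(\xi),\ \frac{w(\xi+\ell\eta)-w(\xi)}\ell\Big).
\]
On the convex set $\mathcal O=\R^d\times\{|\eta|\le2\}$ we have, uniformly in $\ell$,
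\begin{equation}\label{eq:hat}
|\widehat w|+|D\widehat w|\lesssim\norm{w}_{C^2}\lesssim\norm{w}_4 .
\end{equation}
Let $v_a$ be given by Lemma \ref{lem:span} with $z=\ell\eta_0$, so that $\widehat{v_a}(\zeta_0)=a$. Set
\[
R=c\,(\tau/I)^{1/2},\qquad\rho=\tau R/32,\qquad B_R=\{a\in\R^{2d}:|a|\le R\}.
\]
By Lemma \ref{lem:control}(b) we can choose $c\le1$ so that, for all $a\in B_R$,
\begin{equation}\label{eq:cost}
\norm{v_a}_4\le\tfrac12,\qquad\int_0^\tau\norm{h^{v_a}_t}_0^2\dee t\le c_*^2 .
\end{equation}
Note that $\rho\le\tau\le\theta\nu$. Finally, let
\[
\Omega_0=\{\sigma=\tau\}\cap\Big\{\sup_{t\le\tau}\sqrt{2\kappa}\,|\widetilde W_t|\le4\sqrt\theta\Big\}.
\]
By Doob's inequality the second event fails with probability at most $2d\tau/(16\theta)<\frac12$. By independence and \eqref{eq:stay}, $\P(\Omega_0)\ge\frac14$.

\emph{Step 2: the endpoint map is close to a dilation.} Work on $\Omega_0$. For $a\in B_R$ and $t<\tau$ let $U^a_t=u_t+\chi(t)v_a+r^{v_a}_t$, so that $\norm{U^a_t}_4\le3L$. Fix $\zeta\in\{\zeta_0,\zeta_0'\}$ and solve
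\[
\zeta^a_t=\zeta+\int_0^t\widehat{U^a_s}(\zeta^a_s)\dee s+(\sqrt{2\kappa}\,\widetilde W_t,0).
\]
As long as $\zeta^a$ stays in $\mathcal O$, \eqref{eq:hat} gives
\begin{equation}\label{eq:near}
|\zeta^a_t-\zeta_0|\le\rho+CL\tau+4\sqrt\theta\le C\sqrt\theta .
\end{equation}
For small $\theta$ it therefore stays in $\mathcal O$ up to time $\tau$.

For $a,a'\in B_R$, the difference $Z_t=\zeta^a_t-\zeta^{a'}_t$ satisfies $Z_0=0$ and
\[
\dot Z_t=\big[\widehat{U^a_t}(\zeta^a_t)-\widehat{U^a_t}(\zeta^{a'}_t)\big]+\chi(t)\,\widehat{v_{a-a'}}(\zeta^{a'}_t)+\big[\widehat{r^{v_a}_t}-\widehat{r^{v_{a'}}_t}\big](\zeta^{a'}_t).
\]
By \eqref{eq:hat}, \eqref{eq:near}, Lemma \ref{lem:control}(a) and $\widehat{v_{a-a'}}(\zeta_0)=a-a'$,
\[
|\dot Z_t-\chi(t)(a-a')|\le CL|Z_t|+C\sqrt\theta\,|a-a'| .
\]
Gr\"onwall's inequality gives $|Z_t|\le C\tau|a-a'|$. Since $L\tau\le\theta$, the whole right side is then at most $C\sqrt\theta|a-a'|$.

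We now fix $\theta$, small enough for all the preceding requirements and so that this last coefficient is at most $\frac18$. Write $\Psi(a)=\zeta^a_\tau$ when $\zeta=\zeta_0$, and $\Psi'(a)=\zeta^a_\tau$ when $\zeta=\zeta_0'$. Integrating in time,
\begin{equation}\label{eq:dilation}
\Big|\Psi(a)-\Psi(a')-\frac\tau4(a-a')\Big|\le\frac\tau8|a-a'|,
\end{equation}
and the same holds for $\Psi'$. Gr\"onwall's inequality also gives $|\Psi(0)-\Psi'(0)|\le e^{C\theta}\rho$, and we include $e^{C\theta}\le2$ among the requirements on $\theta$. Thus $|\Psi(0)-\Psi'(0)|\le\tau R/16$.

\emph{Step 3: a common ball.} Suppose $|p-\Psi(0)|\le\tau R/8$. By \eqref{eq:dilation}, the map $a\mapsto a-\frac4\tau(\Psi(a)-p)$ is a $\frac12$-contraction of $B_R$ into itself. Its fixed point solves $\Psi(a)=p$. The same argument applies to $\Psi'$. Hence both $\Psi(B_R)$ and $\Psi'(B_R)$ contain the random ball $\mathcal U$ with center $\Psi(0)$ and radius $\tau R/16$.

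Both maps are $\frac{3\tau}8$-Lipschitz, so they increase volume by a factor of at most $(3\tau/8)^{2d}$. For each Borel set $\Gamma\subset\R^{2d}$ it follows that
\begin{equation}\label{eq:lower}
\frac{|\{a\in B_R:\Psi(a)\in\Gamma\}|}{|B_R|}\ge6^{-2d}\,\frac{|\Gamma\cap\mathcal U|}{|\mathcal U|},
\end{equation}
and likewise for $\Psi'$.

\emph{Step 4: removing the control.} Let $\mu=P_\tau((u,x,y),\cdot)$ and $\mu'=P_\tau((u,x,y'),\cdot)$. Fix $a\in B_R$, write $h=h^{v_a}$, and put
\[
\mathcal Z=\exp\Big(-\int_0^\tau\brak{h_t,\mathrm dW_t}_0-\frac12\int_0^\tau\norm{h_t}_0^2\dee t\Big).
\]
By \eqref{eq:cost}, $\E\mathcal Z=1$ and $\E\mathcal Z^2\le e^{c_*^2}$. So the measures $\P$ and $\mathcal Z\P$ differ on any event by at most $\frac12\E|\mathcal Z-1|\le\frac12(e^{c_*^2}-1)^{1/2}\le c_*$.

By Girsanov's theorem, under $\mathcal Z\P$ the two-point process started at $(u,x,y)$ and driven by $(W+\int h,\widetilde W)$ has law $\mu$ at time $\tau$. By Lemma \ref{lem:control}(c), on $\Omega_0$ its value at that time is $(u_\tau,\iota\Psi(a))$. Therefore, for every Borel set $S\subset\Hbf\times\T^d\times\T^d$,
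\[
\mu(S)+c_*\ge\P\big(\Omega_0\cap\{(u_\tau,\iota\Psi(a))\in S\}\big).
\]
Average this over $a\in B_R$. Since $u_\tau$ does not depend on $a$, Fubini's theorem and \eqref{eq:lower} give $\mu(S)+c_*\ge\mathfrak m(S)$, where
\[
\mathfrak m(S)=6^{-2d}\,\E\Big[\mathbf 1_{\Omega_0}\frac1{|\mathcal U|}\int_{\mathcal U}\mathbf 1_S(u_\tau,\iota\zeta)\dee\zeta\Big].
\]
In the same way, $\mu'(S^c)+c_*\ge\mathfrak m(S^c)$. The measure $\mathfrak m$ has mass at least $6^{-2d}/4=3c_*$. Adding the two inequalities gives $\mu(S)+\mu'(S^c)\ge c_*$, as required.

Finally, $\tau\approx\nu^{47}$. Under Assumption \ref{a:poly} we get $\rho^2\approx\tau^3/I\gtrsim\tau^3(\nu\tau)^\alpha\approx\nu^{48\alpha+141}$. \qed

\section{Exponential decay for the two-point motion}\label{sec:decay}

\subsection{The Hardy--Poincar\'e inequality: proof of Proposition \ref{prop:HP}}

Translate so that $x=0$, and extend $G,H$ periodically. On the cube $\mathcal K=[-\pi,\pi]^d$ we have $\dist(0,y)=|y|$. We first show that for every bounded $\psi\in C^1(\mathcal K\setminus\{0\})$ there is a constant $\bar\psi$ with
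\begin{equation}\label{eq:hardy}
\norm{\psi-\bar\psi}_{L^2(\mathcal K)}\lesssim\big\||y|\nabla\psi\big\|_{L^2(\mathcal K)} .
\end{equation}
We may assume the right side is finite. Let $\bar\psi$ be the mean of $\psi$ on $\mathcal K'=\mathcal K\cap\{|y|>1\}$. This is a connected Lipschitz domain, so Poincar\'e's inequality bounds $\norm{\psi-\bar\psi}_{L^2(\mathcal K')}$ by the right side of \eqref{eq:hardy}.

Next let $\psi_1=\vartheta(\psi-\bar\psi)$, where $\vartheta$ is smooth, equals $1$ on $\{|y|\le1\}$ and vanishes on $\{|y|\ge2\}$. Integration by parts gives $d\int\psi_1^2=-2\int\psi_1\,y\cdot\nabla\psi_1$. There is no boundary term at the origin because $\psi_1$ is bounded. Thus
\[
\norm{\psi_1}_{L^2}\le\frac2d\big\||y|\nabla\psi_1\big\|_{L^2}\lesssim\big\||y|\nabla\psi\big\|_{L^2(\mathcal K)}+\norm{\psi-\bar\psi}_{L^2(\mathcal K')},
\]
and \eqref{eq:hardy} follows.

Now fix a smooth probability density $\omega$ supported in the unit ball. For $y\ne0$ put
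\[
\psi(y)=\int_{\R^d}k(y,y')G(y')\dee y',\qquad k(y,y')=(\rho|y|)^{-d}\,\omega\Big(\frac{y'-y}{\rho|y|}\Big).
\]
The kernel is supported in $|y'-y|\le\rho|y|$. It satisfies $\int k\dee y'=1$, $\int\nabla_yk\dee y'=0$ and $|\nabla_yk|\lesssim(\rho|y|)^{-d-1}$. Subtracting $G(y)$ under the integrals and using the hypothesis, we obtain
\[
|\psi(y)-G(y)|+\rho|y|\,|\nabla\psi(y)|\lesssim H(y)+\Mc H(y),\qquad y\in\mathcal K\setminus\{0\}.
\]
By \eqref{eq:hardy} and the maximal inequality, $\norm{G-\bar\psi}_{L^2}\lesssim\rho^{-1}\norm{H}_{L^2}$. Replacing $\bar\psi$ by the mean of $G$ can only decrease the left side. \qed

\subsection{Contraction from a regular velocity}

\begin{lemma}\label{lem:step}
There is $\delta\approx\rho^2$, with $\delta\le\nu$ and independent of $\epsilon$ and $\kappa$, such that for all $F\in\mathcal B_0$ and $(u,x)\in\Hbf\times\T^d$,
\[
\Nc(P_\tau F)(u,x)\le\big(1-\delta\mathbf 1_{\{\norm{u}_4\le L\}}\big)\,\E_{(u,x)}\,\Nc F(u_\tau,x_\tau).
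\]
\end{lemma}

\begin{proof}
If $\norm{u}_4>L$, this follows from \eqref{eq:variance}. Suppose $\norm{u}_4\le L$, and put
\[
\mu_y=P_\tau((u,x,y),\cdot),\qquad G(y)=\int F\dee\mu_y,\qquad H(y)=c_*^{-1/2}\norm{F-G(y)}_{L^2(\mu_y)} .
\]
Let $y\ne x$ and $\dist(y,y')\le\rho\dist(x,y)$. Regard $G(y)-G(y')$ as a constant function. Proposition \ref{prop:overlap} and the triangle inequality give
\[
c_*^{1/2}|G(y)-G(y')|\le\norm{G(y)-G(y')}_{L^2(\mu_y\wedge\mu_{y'})}\le\norm{F-G(y)}_{L^2(\mu_y)}+\norm{F-G(y')}_{L^2(\mu_{y'})}.
\]
So Proposition \ref{prop:HP} applies. Since $\int G=0$, there is $C_1=C_1(d)\ge1$ with
\[
\Nc(P_\tau F)(u,x)=\norm{G}_{L^2}^2\le C_1\rho^{-2}\int\Var_{(u,x,y)}\big[F(u_\tau,x_\tau,y_\tau)\big]\dee y .
\]
Put $\delta=\rho^2/(2C_1)$. Then \eqref{eq:variance} gives $(1+2\delta)\Nc(P_\tau F)(u,x)\le\E_{(u,x)}\Nc F(u_\tau,x_\tau)$. Finally $(1+2\delta)^{-1}\le1-\delta$, because $\delta\le\frac12$.
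\end{proof}

\subsection{Iteration: proof of Theorem \ref{thm:2pt}}

Let $V(u)=1+\frac\delta{4\Ec}\norm{u}_0^2$. We claim that, for $F\in\mathcal B_0$,
\begin{equation}\label{eq:claim}
\Nc F\le V\text{ everywhere}\quad\Longrightarrow\quad\Nc(P_1F)\le(1-\tfrac\delta4)V\text{ everywhere}.
\end{equation}
Assume $\Nc F\le V$ and fix $(u,x)$. By \eqref{eq:variance}, $\Nc(P_tF)(u',x')\le\E_{u'}V(u_t)$ for all $t$ and $(u',x')$. By \eqref{eq:energy} and $e^{-2\nu}\le1-\nu/2$,
\begin{equation}\label{eq:V}
\E_uV(u_1)\le1+\tfrac\delta4+(1-\tfrac\nu2)(V(u)-1).
\end{equation}

\emph{Case 1: $\norm{u}_0^2>8\Ec/\nu$.} Then $\frac\nu4(V(u)-1)\ge\frac\delta2$. Using \eqref{eq:V} and $\delta\le\nu$,
\[
\Nc(P_1F)(u,x)\le1-\tfrac\delta4+(1-\tfrac\nu4)(V(u)-1)\le(1-\tfrac\delta4)V(u).
\]

\emph{Case 2: $\norm{u}_0^2\le8\Ec/\nu$.} Let $t_*$ be given by Proposition \ref{prop:regular} for this $u$, and note that $t_*+\tau\le1$. Apply Lemma \ref{lem:step} to $P_{1-t_*-\tau}F$. By the Markov property and $V\ge1$, for every $(u',x')$,
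\[
\Nc(P_{1-t_*}F)(u',x')\le\E_{u'}V(u_{1-t_*})-\delta\mathbf 1_{\{\norm{u'}_4\le L\}} .
\]
Now use \eqref{eq:variance} over the time $t_*$ and the Markov property again:
\[
\Nc(P_1F)(u,x)\le\E_uV(u_1)-\delta\,\P_u(\norm{u_{t_*}}_4\le L)\le\E_uV(u_1)-\tfrac\delta2 .
\]
By \eqref{eq:V} this is at most $(1-\frac\delta4)V(u)$. The claim \eqref{eq:claim} is proved.

To conclude, normalize so that $\sup\Nc F\le1$, and write $t=n+t'$ with $n$ an integer and $t'\in[0,1)$. Then $\Nc(P_{t'}F)\le1\le V$. Applying \eqref{eq:claim} $n$ times, and using homogeneity, gives
\[
\Nc(P_tF)(u,x)\le e^{-\delta n/4}V(u)\le4e^{-\delta t/4}(1+\norm{u}_0^2).
\]
The theorem follows with $\gamma_0=\delta/8\approx\rho^2$. \qed

\section{Almost-sure mixing: proof of Theorem \ref{thm:main}}\label{sec:finish}

\subsection{Mean-square correlation bounds for admissible solutions}

\begin{lemma}\label{lem:meansq}
Let $u$ be an admissible solution with initial energy at most $K$. For $t_0,\kappa\in[0,1]$, $t\ge t_0$, mean-zero $f\in L^\infty$ and $g\in L^2$,
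\[
\E\brak{f,S^\kappa_{t_0,t}g}^2\lesssim(1+K)^{1/2}e^{-\gamma_0t}\norm{f}_{L^\infty}^2\norm{g}_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
First let $u$ solve System \ref{sys:2D} or \ref{sys:hyp} with deterministic $u_0\in\Hbf$. The quantity $\brak{f,S^\kappa_{0,t}g}$ is the expectation over $\widetilde W$ of $\int f(\phi^t(x))g(x)\dee x$. The function $F(u,x,y)=f(x)f(y)$ lies in $\mathcal B_0$. By Jensen's inequality and Theorem \ref{thm:2pt},
\[
\E\brak{f,S^\kappa_{0,t}g}^2\le\iint g(x)g(y)P_tF(u_0,x,y)\dee y\dee x\le2(1+\norm{u_0}_0^2)^{1/2}e^{-\gamma_0t}\norm{f}_{L^\infty}^2\norm{g}_{L^2}^2 .
\]
The Markov property at time $t_0$, together with \eqref{eq:energy}, now gives the stated bound for each approximation $u^n$ in Definition \ref{def:adm}, with constants independent of $n$.

By Skorokhod's representation we may assume $u^n\to u$ in $\Xc$ almost surely. By \eqref{eq:energylimit} all these paths lie in $\Xc_1$. The correlations are bounded by $\norm{f}_{L^2}\norm{g}_{L^2}$ and converge by Lemma \ref{lem:DL}. Hence the bound passes to the limit.
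\end{proof}

\subsection{Continuity in time and in the diffusivity}

The third estimate below is the logarithmic stability estimate of Crippa and De Lellis \cite{CDL}, applied to a Brownian perturbation; compare \cite{Seis18}. Although weak, it is enough for us, because an exponentially small error requires only exponentially many values of $\log\kappa$.

\begin{lemma}\label{lem:modulus}
Let $u\in\Xc_1$, $0\le t_0\le t$ and $\kappa,\kappa'\in[0,1]$.
\begin{itemize}
\item[(a)] Moving $t_0$ or $t$ across an interval $\mathcal I$ changes $c_{kl}(t_0,t,\kappa)$ by at most $C|k|^2|l|^2\int_{\mathcal I}(1+\norm{u_s}_0)\dee s$.
\item[(b)] If $\kappa,\kappa'>0$, then $|c_{kl}(t_0,t,\kappa)-c_{kl}(t_0,t,\kappa')|\le\sinh\big(\frac12|\log(\kappa/\kappa')|\big)$.
\item[(c)] If $0<\kappa<1$, then $|c_{kl}(t_0,t,\kappa)-c_{kl}(t_0,t,0)|\le\dfrac{C|k|}{|\log\kappa|}\Big(1+\displaystyle\int_{t_0}^t(1+\norm{u_s}_1)\dee s\Big)$.
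\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:DL} and approximation in $L^2_{\rm loc}\Hbf^1$, we may assume $u$ is smooth. For (a), test the equation against $\varphi_k$ and the adjoint equation against $\varphi_l$. In both cases the solution has $L^2$ norm at most $1$.

For (b), let $g_s=S^\kappa_{t_0,s}\varphi_l$ and $f_s=(S^{\kappa'}_{s,t})^*\varphi_k$. Then $\frac{\mathrm d}{\mathrm ds}\brak{f_s,g_s}=(\kappa'-\kappa)\brak{\nabla f_s,\nabla g_s}$. Integrate from $t_0$ to $t$, and use Cauchy--Schwarz and the two energy inequalities. The difference is at most $|\kappa-\kappa'|/(2\sqrt{\kappa\kappa'})$, which is the stated bound.

For (c), let $X^\kappa_s(x),X^0_s(x)\in\R^d$ be the trajectories with and without the noise $\sqrt{2\kappa}\,\widetilde W$, started from $x$ at time $t_0$. Put $Z_s=X^\kappa_s-X^0_s$ and $\Phi(z)=\log(1+|z|^2/\kappa)$. Then $|z||\nabla\Phi(z)|\le2$ and $\kappa\Delta\Phi\le2d$. Recall the pointwise inequality (see \cite{CDL})
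\[
|u_s(\xi)-u_s(\xi')|\lesssim|\xi-\xi'|\big(\Mc|\nabla u_s|(\xi)+\Mc|\nabla u_s|(\xi')\big).
\]
Apply It\^o's formula to $\Phi(Z_s)$, take the expectation $\widetilde\E$ over $\widetilde W$, and integrate in $x$. Both flows preserve volume, so the maximal inequality gives
\[
\int\widetilde\E\,\Phi(Z_t(x))\dee x\lesssim\int_{t_0}^t(1+\norm{u_s}_1)\dee s .
\]
By distinguishing $|z|\le\kappa^{1/4}$ from $|z|>\kappa^{1/4}$, we see that
\[
\min(|z|,1)\le\kappa^{1/4}+\frac{2\Phi(z)}{|\log\kappa|}\lesssim\frac{1+\Phi(z)}{|\log\kappa|}.
\]
The difference in (c) is at most $C|k|\int\widetilde\E\min(|Z_t|,1)\dee x$, and the claim follows.
\end{proof}

\subsection{A single random constant: proof of Proposition \ref{prop:upgrade}}

For $n\ge1$ define
\[
\mathcal P_n=\{(t_0,t,\kappa)\in[0,1]\times[n,n+1]\times[0,1]\},\qquad Y_n^2=(n+1)\int_0^{n+1}(1+\norm{u_s}_1)^2\dee s .
\]
Then $Y_n\ge1$ and $\E Y_n^2\lesssim Mn^2$. By Lemma \ref{lem:modulus}, $c_{kl}$ is almost surely continuous on $\mathcal P_n$, so its supremum is measurable.

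For an integer $J\ge1$, let $\mathcal G\subset\mathcal P_n$ be the grid
\[
t_0,t\in J^{-2}\Z,\qquad\kappa\in\{0\}\cup\{e^{-j/J}:0\le j\le J^2\}.
\]
It has $O(J^6)$ points. Given any point of $\mathcal P_n$, move $t_0$ and $t$ to the grid by Lemma \ref{lem:modulus}(a) and Cauchy--Schwarz. Then move $\kappa$ to the grid, by (b) if $\kappa\ge e^{-J}$ and by (c) otherwise. In total $c_{kl}$ changes by at most $C|k|^2|l|^2Y_n/J$. Therefore
\[
\E\sup_{\mathcal P_n}c_{kl}^2\lesssim\sum_{\mathcal G}\E c_{kl}^2+|k|^4|l|^4J^{-2}\,\E Y_n^2\lesssim MJ^6e^{-\gamma_0n}+M|k|^4|l|^4n^2J^{-2}.
\]
Choose $J=\lceil e^{\gamma_0n/8}\rceil$. The right side is then $O(M|k|^4|l|^4n^2e^{-\gamma_0n/4})$. Since $\sum_k|k|^{-4}<\infty$ for $d\le3$, the random variable
\[
X_n^2=\sum_{k,l}|k|^{-8}|l|^{-8}\sup_{\mathcal P_n}c_{kl}^2
\]
satisfies $\E X_n^2\lesssim Mn^2e^{-\gamma_0n/4}$. Define $D$ by
\[
D^8=2^8+\sum_{n\ge1}e^{\gamma_0(n+1)/8}X_n^2 .
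\]
Then $D\ge2$ and $\E D^8\lesssim M\sum_nn^2e^{-\gamma_0n/8}\lesssim M\gamma_0^{-3}$.

Regard $S^\kappa_{t_0,t}$ as an operator on mean-zero scalars. An operator norm is at most the Hilbert--Schmidt norm, so for $(t_0,t,\kappa)\in\mathcal P_n$,
\[
\norm{S^\kappa_{t_0,t}}_{H^4\to H^{-4}}\le X_n\le D^4e^{-\gamma_0(n+1)/16}\le(De^{-\gamma t})^4 .
\]
For $t\le1$ the final bound also holds, because the left side is at most $1$ and $D\ge2$. Interpolating with $\norm{S^\kappa_{t_0,t}}_{L^2\to L^2}\le1$ gives the result for all $s\in[0,4]$. \qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:energylimit} and Lemma \ref{lem:meansq}, the hypotheses of Proposition \ref{prop:upgrade} hold with $M=C(1+K)/\nu$ and with $\gamma_0$ from Theorem \ref{thm:2pt}. Taking $t_0=0$ gives (i) and (ii) with $\gamma=\gamma_0/64$. Part (iii) is the lower bound on $\gamma_0$ in Theorem \ref{thm:2pt}.
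\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:diss}]
For $t\le2$ the bound follows from \eqref{eq:scalarenergy} and $D\ge2$. Let $t>2$. By \eqref{eq:scalarenergy} there are $t_0\in[0,1]$ and $t_1\in[t-1,t]$ with $\norm{g_{t_i}}_{H^1}^2\le\norm{g}_{L^2}^2/(2\kappa)$ for $i=0,1$. By uniqueness, $g_{t_1}=S^\kappa_{t_0,t_1}g_{t_0}$ and $g_t=S^\kappa_{t_1,t}g_{t_1}$. Proposition \ref{prop:upgrade} with $s=1$ gives
\[
\norm{g_t}_{L^2}^2\le\norm{g_{t_1}}_{L^2}^2\le\norm{g_{t_1}}_{H^1}\norm{g_{t_1}}_{H^{-1}}\le\frac{De^{-\gamma(t-1)}}{2\kappa}\norm{g}_{L^2}^2 .
\]
Since $e^\gamma\le2$, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lyap}]
Take $\kappa=0$, and write $c_dr^d$ for the measure of a small ball of radius $r$. For $R\ge1$ and small $\ell>0$, the function
\[
F(u,x,y)=\mathbf 1_{\{\dist(x,y)\le R\ell\}}-c_d(R\ell)^d
\]
lies in $\mathcal B_0$ and has $\Nc F\le c_d(R\ell)^d$. Average $P_nF(u_0,x,y)$ over the ball $\dist(x,y)\le\ell$. Cauchy--Schwarz and Theorem \ref{thm:2pt} give
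\[
\frac1{c_d\ell^d}\int_{\dist(x,y)\le\ell}\P\big(\dist(\phi^n(x),\phi^n(y))\le R\ell\big)\dee y\le c_d(R\ell)^d+2(1+\norm{u_0}_0^2)^{1/2}R^{d/2}e^{-\gamma_0n}.
\]
If the operator norm $|D_x\phi^n|$ is less than $R$, then for all small $\ell$ the event on the left occurs for every $y$ in the ball. Letting $\ell\to0$ and using Fatou's lemma,
\[
\P(|D_x\phi^n|<R)\le2(1+\norm{u_0}_0^2)^{1/2}R^{d/2}e^{-\gamma_0n}.
\]
With $R=e^{\gamma_0n/d}$ the right side is summable in $n$. By the Borel--Cantelli lemma, the lower limit in the statement is almost surely at least $\gamma_0/d\ge\gamma$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ACF} A. Agresti, W. Cooperman and P. Flynn, \emph{Stability of negative-regularity mixing and applications to stochastic fluids}, arXiv:2611.03519.

\bibitem{BBPSchaos} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, \emph{Lagrangian chaos and scalar advection in stochastic fluid mechanics}, J. Eur. Math. Soc. 24 (2022).

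\bibitem{BBPS} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, \emph{Almost-sure exponential mixing of passive scalars by the stochastic Navier--Stokes equations}, Ann. Probab. 50 (2022); arXiv:1905.03869.

\bibitem{BBPSdiff} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, \emph{Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes}, Probab. Theory Related Fields 179 (2021).

\bibitem{BFPS} J. Bedrossian, P. Flynn and S. Punshon-Smith, \emph{Negative regularity mixing for random volume preserving diffeomorphisms}, arXiv:2410.19251.

\bibitem{Bressan} A. Bressan, \emph{A lemma and a conjecture on the cost of rearrangements}, Rend. Sem. Mat. Univ. Padova 110 (2003).

\bibitem{CZ} D. Chen and Y. Zheng, \emph{Lagrangian chaos for the 2D Navier--Stokes equations driven by mildly degenerate noise}, arXiv:2603.26806.

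\bibitem{CR} W. Cooperman and K. Rowan, \emph{Exponential scalar mixing for the 2D Navier--Stokes equations with degenerate stochastic forcing}, Invent. Math. 243 (2026).

\bibitem{CDG} M. Coti Zelati, T. D. Drivas and R. S. Gvalani, \emph{Mixing by statistically self-similar Gaussian random fields}, J. Stat. Phys. 191 (2024).

\bibitem{CDL} G. Crippa and C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008).

\bibitem{DD} G. Da Prato and A. Debussche, \emph{Ergodicity for the 3D stochastic Navier--Stokes equations}, J. Math. Pures Appl. 82 (2003).

\bibitem{DPZ} G. Da Prato and J. Zabczyk, \emph{Ergodicity for infinite-dimensional systems}, Cambridge University Press, 1996.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov, \emph{Sample path properties of the stochastic flows}, Ann. Probab. 32 (2004).

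\bibitem{EMS} W. E, J. C. Mattingly and Ya. Sinai, \emph{Gibbsian dynamics and ergodicity for the stochastically forced Navier--Stokes equation}, Comm. Math. Phys. 224 (2001).

\bibitem{FG} F. Flandoli and D. Gatarek, \emph{Martingale and stationary solutions for stochastic Navier--Stokes equations}, Probab. Theory Related Fields 102 (1995).

\bibitem{FGT} C. Foias, C. Guillop\'e and R. Temam, \emph{New a priori estimates for Navier--Stokes equations in dimension 3}, Comm. Partial Differential Equations 6 (1981).

\bibitem{Fur} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).

\bibitem{HM} M. Hairer and J. C. Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. 164 (2006).

\bibitem{IKX} G. Iyer, A. Kiselev and X. Xu, \emph{Lower bounds on the mix norm of passive scalars advected by incompressible enstrophy-constrained flows}, Nonlinearity 27 (2014).

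\bibitem{KS} S. Kuksin and A. Shirikyan, \emph{Mathematics of two-dimensional turbulence}, Cambridge University Press, 2012.

\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995).

\bibitem{NFS} V. Navarro-Fern\'andez and C. Seis, \emph{Exponential mixing by random cellular flows}, arXiv:2502.17273.

\bibitem{NZZ} V. Nersesyan, D. Zhang and C. Zhou, \emph{On the chaotic behavior of the Lagrangian flow of the 2D Navier--Stokes system with bounded degenerate noise}, arXiv:2406.17612.

\bibitem{Odasso} C. Odasso, \emph{Exponential mixing for the 3D stochastic Navier--Stokes equations}, Comm. Math. Phys. 270 (2007).

\bibitem{Rowan} K. Rowan, \emph{On anomalous diffusion in the Kraichnan model and correlated-in-time variants}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{Seis13} C. Seis, \emph{Maximal mixing by incompressible fluid flows}, Nonlinearity 26 (2013).

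\bibitem{Seis18} C. Seis, \emph{Optimal stability estimates for continuity equations}, Proc. Roy. Soc. Edinburgh Sect. A 148 (2018).

\bibitem{SS} B. I. Shraiman and E. D. Siggia, \emph{Scalar turbulence}, Nature 405 (2000).

\bibitem{Vir} A. D. Virtser, \emph{On products of random matrices and operators}, Theory Probab. Appl. 24 (1980).

\bibitem{Xiang} S. Xiang, \emph{Small-time local stabilization of the two-dimensional incompressible Navier--Stokes equations}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 40 (2023).

\end{thebibliography}

\end{document}
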